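\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Systems of quadratic BSDEs: an a priori bound on $Y$ gives well-posedness and a bound on $Z$}
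\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study systems of backward stochastic differential equations (BSDEs) whose generator is quadratic in $z$. We prove that an a priori estimate of the supremum norm of $Y$, uniform with respect to the arguments $(t,x,y)$ of the generator, is enough for global well-posedness. For Lipschitz data, which may be path-dependent and driven by a degenerate diffusion, there is a unique solution and $Z$ is bounded. Existence and uniqueness extend to uniformly continuous terminal conditions. We assume no smallness, no triangular structure, no Lyapunov function and no ellipticity. The result applies to incomplete market equilibria, to stochastic differential games, and to semilinear parabolic systems with a bounded invariant region. Examples show that it fails for discontinuous terminal conditions and for every superquadratic power.
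\end{abstract}

\section{Introduction}

Lipschitz BSDEs were solved in any dimension by Pardoux and Peng \cite{PP}, and scalar BSDEs with a quadratic generator and a bounded terminal condition by Kobylanski \cite{Kob}. For scalar equations, regular data give more than a solution. The work of Richou \cite{Ric} on Markovian equations is built on the fact that Lipschitz data and additive noise produce a bounded process $Z$, whatever the growth of the generator in $z$. Briand and Richou \cite{BR} obtained the same bound for quadratic generators with multiplicative noise and path-dependent data. Once $Z$ is bounded, the equation is a Lipschitz one, so the Feynman--Kac formula and the usual numerical schemes become available. These proofs remove the linearized generator by a change of probability, which cannot be done when $Y$ is a vector.

Quadratic systems arise in nonzero-sum games and in equilibrium problems, and their solvability is one of the open problems listed by Peng \cite{Peng}. Tevzadze \cite{Tev} solved them for small data, and Frei and dos Reis \cite{FR} showed that large bounded data may have no solution. Global results have been proved for generators with a special, diagonal or triangular structure \cite{CN,HT,JZ,Jac}; see \cite{FHT} for recent work on unbounded data. Harter and Richou \cite{HR} obtain a bounded $Z$ from a sufficiently small a priori BMO bound. Wang \cite{Wang} recently showed, for a two-player game, that uniqueness can fail for bounded measurable data.

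The closest earlier result is due to Xing and \v Zitkovi\'c \cite{XZ}. For Markovian systems driven by a uniformly elliptic diffusion, they construct a solution from two separate ingredients. The first is an a priori bound on $Y$. The second is a Lyapunov function, which they build under the structure condition of Bensoussan and Frehse \cite{BF}. For elliptic systems, regularity under several structure conditions coming from games is proved by Beck, Bul\'\i\v cek and Frehse \cite{BBF}. These arguments rely on the smoothing effect of a nondegenerate operator in finite dimension.

Our first aim is to show that the a priori bound suffices by itself. Consider for instance
$$Y_t=\xi+\int_t^T f(Z_s)ds-\int_t^T Z_sdW_s,\qquad \abs{f(z)-f(z')}\le K(1+\abs z+\abs{z'})\abs{z-z'},$$
with $Y$ in $\R^N$. Suppose that, on some horizon larger than $T$, an estimate $\norm Y_\infty\le\Phi(\norm\xi_\infty)$ with $\Phi$ nondecreasing holds for the solutions such that $Y$ and $\int\abs Z^2ds$ are bounded. Then the system has exactly one bounded solution whenever $\xi$ is a bounded uniformly continuous functional of the path of a diffusion with Lipschitz coefficients and bounded volatility. If the functional is Lipschitz, then $Z$ is bounded. Theorem~\ref{thm main} also allows $f$ to depend on $(t,x,y)$, and it only needs the estimate for terminal values close to the range of $\xi$. To our knowledge, outside the uniformly elliptic Markovian setting, uniqueness and the bound on $Z$ were not known in general even under the Bensoussan--Frehse condition.

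The proof has two parts. First we show that the a priori bound controls the energy $\E\int\abs Z^2ds$, and that on a short interval this energy is small when the terminal value is almost deterministic. If either statement failed, translated copies of the offending solutions could be chained together to carry $Y$ arbitrarily far. Secondly, we show that the energy cannot concentrate near a given time. Among many nested time scales, one carries little energy. On that scale $Y$ is almost a martingale, and so it is almost deterministic at the next one.

Several ideas are borrowed. The first part is a probabilistic relative of the sliding method \cite{BN}, performed in the space of values. The link between regularity and the absence of nontrivial solutions with a deterministic terminal value goes back to Kendall's work on harmonic maps \cite{Ken}. We measure regularity by the decoupling of Geiss and Ylinen \cite{GL}. Cutting $[0,T]$ into intervals of small BMO norm is a standard device for systems \cite{Fre,HR,JZ}.

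Our second aim is to describe the scope of this result. We check the a priori bound under the condition (wAB) of \cite{XZ}, and when there is a bounded invariant domain, which need not be convex. We also treat unbounded Lipschitz terminal conditions. In the other direction, uniqueness fails for a terminal function with one jump, and the scalar bound on $Z$ of \cite{Ric} fails for systems with any superquadratic power. Our constants come from compactness arguments and are not explicit. We also do not recover all of \cite{XZ}, which allows rougher coefficients and terminal functions of faster growth.

Section 2 contains the main theorem and derives it from two energy estimates, which are proved in Section 3. Applications are given in Section 4 and counterexamples in Section 5. Two routine lemmas are proved in the appendix.

\paragraph{Notations}
We work on the canonical space of a $d$-dimensional Brownian motion $(W_t)_{t\ge0}$, with its augmented filtration $(\cF_t)$, and we write $\E_t=\E[\,\cdot\,|\cF_t]$. Vectors and matrices carry the Euclidean norm, and $z^i$ is the $i$-th row of $z\in\R^{N\times d}$. Open and closed balls are denoted by $B(y,r)$ and $\bar B(y,r)$. The letter $C$ denotes constants that may change from line to line.

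Let $W'$ be an independent copy of $W$, defined on the product space. For $s\le t$, let $W^{s,t}$ be the Brownian motion that has the increments of $W'$ on $[s,t]$ and those of $W$ elsewhere. For a random variable or a process $\zeta=\zeta(W)$ we set $\zeta^{s,t}=\zeta(W^{s,t})$. Since $\E_t\zeta^{s,t}=\E_s\zeta$, Jensen's inequality gives
\begin{equation}\label{jensen}
\E_s\abs{\E_t\zeta-\E_s\zeta}^2\le\E_s\abs{\zeta-\zeta^{s,t}}^2 .
\end{equation}

The data are an $\cF_T$-measurable $\xi$ with values in $\R^N$ and a continuous adapted process $X$ with values in $\R^m$. We study the system
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^Tf(s,X_s,Y_s,Z_s)ds-\int_t^TZ_sdW_s .
\end{equation}
In a solution, $Y$ is continuous and adapted, and $Z$ is progressively measurable and almost surely square integrable in time.

\section{Existence, uniqueness and boundedness of $Z$}

We ask that the data react little when a short piece of the noise is resampled.

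\paragraph{Assumption (F.1).}
There is a nondecreasing function $\varpi$ with $\varpi(0+)=0$ such that, for all $0\le s\le t\le T$,
$$\E_s\Big[\abs{\xi-\xi^{s,t}}^2+\sup_{u\le T}\abs{X_u-X_u^{s,t}}^2\Big]\le\varpi(t-s)\quad\text{a.s.}$$

\paragraph{Assumption (F.2).}
Assumption (F.1) holds with $\varpi(h)=\Lambda h$ for some constant $\Lambda$.

\begin{rem}\label{rem data}
Let $X$ solve
\begin{equation}\label{sde}
X_t=x+\int_0^tb(s,X_s)ds+\int_0^t\sigma(s,X_s)dW_s,
\end{equation}
where $b$ and $\sigma$ are uniformly Lipschitz in $x$, and $b(\cdot,0)$ and $\sigma$ are bounded. Doob's inequality and Gronwall's lemma give $\E_s\sup_u|X_u-X^{s,t}_u|^2\le C(t-s)$. So (F.2) holds for $\xi=g(X)$ if $g$ is Lipschitz on $C([0,T];\R^m)$. By the Gaussian Poincar\'e inequality, it also holds if $\xi$ has a bounded Malliavin derivative. A bounded uniformly continuous $g$ is a uniform limit of Lipschitz functionals.
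\end{rem}

We write $\theta=(t,x,y)$ and $\Theta=[0,T]\times\R^m\times\R^N$.

\paragraph{Assumption (B.1).}
The function $f:\Theta\times\R^{N\times d}\to\R^N$ is Borel, and there is $K\ge1$ such that, for all values of the variables,
\begin{enumerate}
\item $\abs{f(\theta,0)}\le K$;
\item $\abs{f(\theta,z)-f(\theta,z')}\le K(1+\abs z+\abs{z'})\abs{z-z'}$;
\item $\abs{f(t,x,y,z)-f(t,x',y',z)}\le K(1+\abs z^2)(\abs{x-x'}+\abs{y-y'})$.
\end{enumerate}
In particular $\abs{f(\theta,z)}\le2K(1+\abs z^2)$.

To state the a priori bound we read the equation forward in time. A \emph{trajectory} is a process
$$Y_t=Y_0-\int_0^tf(\theta_s,Z_s)ds+\int_0^tZ_sdW_s,\qquad0\le t\le\tau,$$
where $Y_0\in\R^N$, $\tau$ is a bounded stopping time, $\theta$ and $Z$ are progressively measurable with values in $\Theta$ and $\R^{N\times d}$, and
$$A_t:=\int_0^t\abs{Z_s}^2ds$$
is almost surely finite at $t=\tau$. Its \emph{duration} is $\norm\tau_\infty$. A trajectory, or a solution of \eqref{bsde}, is \emph{tame} if $\sup\abs Y$ and $\int\abs Z^2ds$ belong to $L^\infty$.

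\paragraph{Assumption (B.2).}
There are an open set $\cO\subset\R^N$, a horizon $T'>T$ and a constant $M$ such that every tame trajectory of duration at most $T'$ with $Y_\tau\in\cO$ a.s.\ satisfies $\abs{Y_0}\le M$.

\begin{rem}
If $f$ depends only on $z$, the estimate $\norm Y_\infty\le\Phi(\norm\xi_\infty)$ for tame solutions on $[0,T']$ gives (B.2) for every ball $\cO$: it suffices to set $Z=0$ after $\tau$. In general, (B.2) asks that the estimate survive when $(s,X_s,Y_s)$ is replaced by an arbitrary process in the generator. Tameness makes it easy to check, since Novikov's condition is then automatic.
\end{rem}

A trajectory can be stopped, and it can be translated by a constant vector without changing $\theta$ and $Z$. It can also be \emph{restarted} at a stopping time $\rho\le\tau$: for almost every $\omega$, freezing the path up to $\rho(\omega)$ and shifting time gives a trajectory issued from $Y_\rho(\omega)$, whose expectations are the conditional expectations given $\cF_\rho$. This is the usual conditioning property of the Wiener space; see \cite{CTT}. In the same way, a solution of \eqref{bsde} restarted at time $t$ is almost surely a trajectory.

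Let $\cU$ be the set of starting points of the tame trajectories that have duration less than $T'$ and end a.s.\ in a compact subset of $\cO$. By translation $\cU$ is open, and
$$\cO\subset\cU\subset\bar B(0,M).$$
A solution of \eqref{bsde} is \emph{admissible} if $Y$ takes its values in a compact subset of $\cU$. Suppose that $\xi$ takes its values in a compact set $\cK_0$ with $\cK_0+\bar B(0,r)\subset\cO$ and $r>0$. By restarting and translating, every tame solution on an interval $[t_0,T]$ takes its values in the compact set
\begin{equation}\label{compact}
\{y:B(y,r)\subset\cU\}.
\end{equation}
So tame solutions are admissible.

\begin{thm}\label{thm main}
Let (B.1) and (B.2) hold, and let $\xi$ take its values in a compact subset of $\cO$.
\begin{enumerate}
\item Under (F.1), the system \eqref{bsde} has at most one admissible solution.
\item Under (F.2), it has an admissible solution, and $Z$ is bounded.
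\item If $\xi_n\to\xi$ in $L^\infty$ and each pair $(\xi_n,X)$ satisfies (F.2), with a constant that may depend on $n$, then \eqref{bsde} has exactly one admissible solution.
\item Given a compact set $\cK\subset\cU$ and a modulus $\varpi$, there is a constant $C$ with the following property. If $(Y,Z)$ and $(\bar Y,\bar Z)$ are solutions with $Y,\bar Y$ in $\cK$, and their data $(\xi,X)$ and $(\bar\xi,\bar X)$ satisfy (F.1) with $\varpi$, then
$$\abs{Y_t-\bar Y_t}^2+\E_t\int_t^T\abs{Z_s-\bar Z_s}^2ds\le C\,\E_t\Big[\abs{\xi-\bar\xi}^2+\sup_{u\le T}\abs{X_u-\bar X_u}^2\Big].$$
\end{enumerate}
If (B.2) holds for every ball $\cO$, uniqueness holds among all solutions such that $Y$ is bounded.
\end{thm}

Besides \eqref{compact}, the proof uses (B.2) only through the following proposition, proved in Section 3.

\begin{prop}\label{prop energy}
Let (B.1) and (B.2) hold and let $\cK\subset\cU$ be compact.
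\begin{enumerate}
\item There are $\eta_0\in(0,1)$ and $C_0$ such that every trajectory with values in $\cK$ and duration at most $\eta_0$ satisfies $\E A_\tau\le C_0$.
\item For every $\eps>0$ there is $\eta>0$ with the following property. If a trajectory has values in $\cK$ and duration at most $\eta$, and $\E\abs{Y_\tau-c}\le\eta$ for some $c\in\R^N$, then $\E A_\tau\le\eps$.
\end{enumerate}
\end{prop}

We also need two standard lemmas, proved in the appendix. Given $\eps_0>0$, an interval $[a,b]$ is \emph{short for $Z$} if
$$\E_t\int_t^b(1+\abs{Z_s}^2)ds\le\eps_0\quad\text{a.s., for all }t\in[a,b].$$

\begin{lem}\label{lem stab}
Under (B.1) there are $\eps_0>0$ and $C_1\ge1$, depending only on $K$, such that the following holds. Let $(Y,Z)$ and $(\bar Y,\bar Z)$ be solutions on $[t,T]$ with data $(\xi,X)$ and $(\bar\xi,\bar X)$, and with $\sup|Y|,\sup|\bar Y|\in L^2$. If $[t,T]$ can be divided into $k$ intervals that are short for both $Z$ and $\bar Z$, then the inequality of Theorem~\ref{thm main}.4 holds with $C=C_1^k$. The same is true in the filtration generated by $(W,W')$.
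\end{lem}

\begin{lem}\label{lem local}
Under (B.1), for every $\Lambda'>0$ there is $h>0$ such that the following holds. Let $t_0\le T$ and $\zeta\in L^2(\cF_{t_0})$. Assume that $\E_s|\zeta-\zeta^{s,t}|^2$ and $\E_s\sup_u|X_u-X^{s,t}_u|^2$ are at most $\Lambda'(t-s)$ for all $s\le t\le t_0$. Then the system with value $\zeta$ at time $t_0$ has a solution on $[(t_0-h)^+,t_0]$ with $\abs Z^2\le4\Lambda'$. If $\zeta$ is bounded, so is $Y$.
\end{lem}

From now on $\eps_0$ is the constant of Lemma~\ref{lem stab}.

\paragraph{Proof of the theorem}
Fix a compact set $\cK\subset\cU$ and a modulus $\varpi$. Let $\mathfrak S$ be the family of all solutions, each defined on its own interval $[t_0,T]$, such that $Y$ takes its values in $\cK$ and the data satisfy (F.1) with $\varpi$. We put $Z=0$ before $t_0$. An interval is \emph{good} if it is short for all members of $\mathfrak S$.

Suppose that $[u,T]$ can be divided into $k(u)$ good intervals, with the convention $k(T)=0$. Take a member of $\mathfrak S$ with $t_0\le u$, and let $s\le t\le u$. On $[u,T]$ the processes $W$ and $W^{s,t}$ have the same increments. Hence $(Y^{s,t},Z^{s,t})$ solves \eqref{bsde} on $[u,T]$ with data $(\xi^{s,t},X^{s,t})$. In the filtration of $(W,W')$, the good intervals are short for both $Z$ and $Z^{s,t}$. Lemma~\ref{lem stab} and (F.1) give
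\begin{equation}\label{propag}
\E_s\abs{Y_u-Y_u^{s,t}}^2\le C_1^{k(u)}\varpi(t-s),\qquad s\le t\le u .
\end{equation}

\begin{lem}\label{lem slice}
The interval $[0,T]$ can be divided into finitely many good intervals.
\end{lem}

\paragraph{Proof of the lemma}
Let $t_*$ be the infimum of the times $u$ such that $[u,T]$ can be so divided. A subinterval of a good interval is good. It is therefore enough to show that some neighborhood of $t_*$ in $[0,T]$ is good.

Let $\eta\le\min(\eta_0,\eps_0/2)$ be given by Proposition~\ref{prop energy}.2 for $\eps=\eps_0/2$, and fix an integer $n$ with $2K(1+C_0)/n\le\eta/2$. Starting from $h_0=\eta/2$, we choose successively $h_0>h_1>\dots>h_n>0$ such that, with $u_j=(t_*+h_j)\wedge T$,
\begin{equation}\label{scales}
C_1^{k(u_j)}\varpi(2h_{j+1})\le\eta^2/4,\qquad0\le j<n .
\end{equation}
This is possible because $k(u_j)$ is finite. We claim that $I=[(t_*-h_n)^+,u_n]$ is good.

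Take a member of $\mathfrak S$ and $t\in I$ with $t\ge t_0$. Since $u_0-t\le\eta$, Proposition~\ref{prop energy}.1, applied to the solution restarted at $t$, gives
$$\sum_{j=0}^{n-1}\E_t\int_{u_{j+1}}^{u_j}\abs{f(s,X_s,Y_s,Z_s)}ds\le2K(1+C_0).$$
So the events $\Gamma_j\in\cF_t$ on which the $j$-th term is at most $\eta/2$ cover almost all of the probability space. By \eqref{bsde},
$$Y_{u_{j+1}}-\E_tY_{u_j}=\big(\E_{u_{j+1}}Y_{u_j}-\E_tY_{u_j}\big)+\E_{u_{j+1}}\int_{u_{j+1}}^{u_j}f(s,X_s,Y_s,Z_s)ds .$$
We have $0\le u_{j+1}-t\le2h_{j+1}$. By \eqref{jensen}, \eqref{propag} and \eqref{scales}, the norm of the first term has conditional expectation at most $\eta/2$ given $\cF_t$. Therefore
$$\E_t\abs{Y_{u_{j+1}}-\E_tY_{u_j}}\le\eta\quad\text{on }\Gamma_j .$$
On $\Gamma_j$ we apply Proposition~\ref{prop energy}.2 to the solution restarted at $t$ and stopped at $u_{j+1}$, with $c=\E_tY_{u_j}$. Since $u_n\le u_{j+1}$, we get $\E_t\int_t^{u_n}\abs{Z_s}^2ds\le\eps_0/2$ a.s. The same bound follows for $t<t_0$ by conditioning. Finally $I$ has length at most $\eps_0/2$, so it is good.
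\cqfd

Lemmas~\ref{lem stab} and~\ref{lem slice} give point 4, and point 1 follows.

For point 2, let $\cK$ be the set \eqref{compact}. By Lemma~\ref{lem slice} and \eqref{propag} there is $\Lambda'\ge\Lambda$, independent of $t_0$, such that every solution on $[t_0,T]$ with $Y$ and $Z$ bounded satisfies
$$\E_s\abs{Y_{t_0}-Y_{t_0}^{s,t}}^2\le\Lambda'(t-s),\qquad s\le t\le t_0 .$$
Lemma~\ref{lem local} extends such a solution to $[(t_0-h)^+,T]$, with $Y$ and $Z$ still bounded and with $h$ independent of $t_0$. Starting from $t_0=T$ we reach $0$ in finitely many steps, and $\abs Z^2\le4\Lambda'$.

For point 3, we may assume that all the $\xi_n$ take their values in one compact subset of $\cO$. Let $\Lambda_n$ be their constants in (F.2). For all $n$ and $k$,
$$\E_s\abs{\xi_n-\xi_n^{s,t}}^2\le2\Lambda_k(t-s)+8\norm{\xi_n-\xi_k}_\infty^2 .$$
Hence the pairs $(\xi_n,X)$ and $(\xi,X)$ satisfy (F.1) with a common modulus. The solutions $(Y^n,Z^n)$ given by point 2 lie in one set \eqref{compact}. By point 4, $(Y^n)$ is a Cauchy sequence for the uniform norm and $(Z^n)$ is a Cauchy sequence in $L^2(dt\otimes d\P)$. By (B.1) the generators converge in $L^1(dt\otimes d\P)$. So the limit is an admissible solution, and it is unique by point 1.

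For the last assertion, we take for $\cO$ a ball that contains the closed ranges of the two solutions to be compared.
\cqfd

\section{From the a priori bound to energy estimates}

In this section we prove Proposition~\ref{prop energy}. We only use (B.2) and the first two points of (B.1), and $\Theta$ could be any Borel set of parameters.

\subsection{A sliding lemma}

\begin{lem}\label{lem dpp}
Let $\cC\subset\cU$ be compact. There is $\eta>0$ such that every tame trajectory of duration at most $\eta$ that ends a.s.\ in $\cC$ starts in $\cU$.
\end{lem}

\paragraph{Proof of the lemma}
For each $y\in\cC$ choose a trajectory $Y^y$ issued from $y$ as in the definition of $\cU$. Choose $r_y>0$ such that its translates by vectors of norm at most $r_y$ all end in one compact subset of $\cO$. Cover $\cC$ by finitely many balls $B(y_i,r_{y_i})$. For some $\eta>0$, all the $Y^{y_i}$ have duration at most $T'-2\eta$.

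Given a trajectory as in the statement, let $i$ be the first index with $Y_\tau\in B(y_i,r_{y_i})$. Continue after $\tau$ with $Y^{y_i}+Y_\tau-y_i$, driven by $W_{\tau+\cdot}-W_\tau$. The resulting trajectory is tame, has duration less than $T'$, and ends in a compact subset of $\cO$.
\cqfd

The next lemma plays the role of a strong maximum principle. It moves the starting point in any direction, and changes the end point only on a prescribed event.

\begin{lem}\label{lem steer}
For all $L,p,r>0$ there is $\gamma>0$ such that the following holds. Let $Y$ be a tame trajectory with $\tau\le1$ and $A_\tau\le L$, let $\Gamma\in\cF_\tau$ with $\P(\Gamma)\ge p$, and let $\abs v\le\gamma$. Then there is a tame trajectory $\bar Y$ on $[0,\tau]$ such that
$$\bar Y_0=Y_0+v,\qquad\abs{\bar Y_\tau-Y_\tau}\le r\mathbf 1_\Gamma .$$
\end{lem}

\paragraph{Proof of the lemma}
Write $\P(\Gamma|\cF_t)=\P(\Gamma)+\int_0^t\mu_sdW_s$ and set
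$$\Xi_t=\P(\Gamma|\cF_t)-\int_0^t\abs{\mu_s}^2ds,\qquad\rho=\tau\wedge\inf\{t:\Xi_t=0\}.$$
On $[0,\rho]$ we have $0\le\Xi\le1$, and $\int_0^\rho\abs\mu^2ds\le1$. Outside $\Gamma$ we have $\Xi_\tau\le0$, hence $\Xi_\rho=0$. Put $\kappa=10K^2$, $r_0=\min(r,1/(16K))$ and
$$S_t=r_0\,\Xi_t^6\,e^{\kappa(t+A_t-1-L)},\qquad\gamma=r_0\,p^6e^{-\kappa(1+L)} .$$
Then $S_0\ge\gamma$, and $S\le r_0\Xi^6$ on $[0,\rho]$. Before $\rho$, It\^o's formula gives $dS=S(\phi\,dW+a\,dt)$ with
$$\phi=\frac{6\mu}{\Xi},\qquad a=(15-6\Xi)\frac{\abs\mu^2}{\Xi^2}+\kappa(1+\abs Z^2)\ge\frac14\abs\phi^2+\kappa(1+\abs Z^2).$$
We solve, path by path, the differential equation in $\R^N$
$$\dot V=-aV-S^{-1}\big(f(\theta,Z+SV\phi)-f(\theta,Z)\big),\qquad V_0=v/S_0 ,$$
where $V$ is a column and $\phi$ is a row. The right side is locally Lipschitz in $V$, with a constant that is integrable in time as long as $\Xi$ stays away from $0$. When $\abs V\le2$, its second term has norm at most
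$$K\big(1+2\abs Z+2S\abs\phi\big)\abs\phi\abs V\le\Big(\frac14\abs\phi^2+2K^2(1+2\abs Z)^2\Big)\abs V\le a\abs V .$$
So $\abs V$ is nonincreasing, and there is an adapted solution on $[0,\rho)$ with $\abs V\le1$.

On $[0,\rho)$ set $D=SV$ and $H=SV\phi$. Then
$$dD=-\big(f(\theta,Z+H)-f(\theta,Z)\big)dt+H\,dW,\qquad\abs D\le r_0\Xi^6,\qquad\abs H\le6\abs\mu .$$
Thus $\int_0^\rho\abs H^2ds\le36$, and $D$ extends continuously to $\rho$. If $\rho<\tau$, then $D_\rho=0$ and we put $D=0$ and $H=0$ on $[\rho,\tau]$. The trajectory $\bar Y=Y+D$, with integrand $Z+H$, has the required properties.
\cqfd

\begin{lem}\label{lem slide}
Let $\cC\subset\cU$ be compact and let $c\in\cC$. Assume that for every $r>0$ there are $L,p>0$ with the following property: for all $y\in\cC$ and $\eta>0$ there is a trajectory of duration at most $\eta$ such that
\begin{equation}\label{reach}
\abs{Y_0-y}\le\eta,\qquad\sup_{t\le\tau}\dist(Y_t,\cC)\le\eta,\qquad A_\tau\le L,\qquad\P(\abs{Y_\tau-c}\le r)\ge p .
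\end{equation}
Then $\cC=\{c\}$.
\end{lem}

\paragraph{Proof of the lemma}
The set $\cC$ is connected. Otherwise it would be the union of two disjoint nonempty compact sets. For $y$ in the one that does not contain $c$, and $r,\eta$ small, \eqref{reach} would contradict the continuity of $Y$.

Fix $r>0$, and let $\gamma$ be given by Lemma~\ref{lem steer} for $L,p,r$. We claim that, for all $w\in\R^N$,
\begin{equation}\label{step}
\cC+w\subset\cU\quad\text{and}\quad\bar B(c+w,2r)\subset\cU\qquad\Longrightarrow\qquad\cC+B(w,\gamma)\subset\cU .
\end{equation}
Indeed, for some $\delta>0$ the compact set $\cC^*=(\cC+\bar B(w,\delta))\cup\bar B(c+w,2r)$ lies in $\cU$. Let $y\in\cC$ and take a trajectory as in \eqref{reach} with $\eta\le\delta$ small. It is tame. Apply Lemma~\ref{lem steer} with $\Gamma=\{\abs{Y_\tau-c}\le r\}$, and translate by $w$. From every point of $\bar B(Y_0+w,\gamma)$ we obtain a tame trajectory of duration at most $\eta$ that ends in $\cC^*$. By Lemma~\ref{lem dpp}, this ball lies in $\cU$ when $\eta$ is small enough. Letting $\eta\to0$ gives $B(y+w,\gamma)\subset\cU$, which is \eqref{step}.

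The set $G=\{w:\cC+w\subset\cU\}$ is an open subset of $\cU-c$ that contains $0$. It is also closed in $\cU-c$. To see this, let $w_k\in G$ tend to $w\in\cU-c$, choose $r$ with $\bar B(c+w,3r)\subset\cU$, and apply \eqref{step} to $w_k$ for large $k$.

Let $\mathcal V$ be the connected component of $\cU$ that contains $c$. We have shown that $\mathcal V-c\subset G$. So for $y\in\mathcal V$ the set $y+(\cC-c)$ lies in $\cU$. It is connected and contains $y$, hence it lies in $\mathcal V$. Therefore
$$\mathcal V+(\cC-c)\subset\mathcal V .$$
By (B.2) the set $\mathcal V$ is bounded, and this forces $\cC=\{c\}$.
\cqfd

\subsection{Proof of Proposition~\ref{prop energy}}

We start with a simple estimate. If a trajectory stays in $\bar B(c,\delta)$ with $\delta\le1/(8K)$, then the drift of $\abs{Y-c}^2$ is at least $\abs Z^2-4K\delta(1+\abs Z^2)\ge(\abs Z^2-1)/2$. After localization we obtain
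\begin{equation}\label{smallball}
\E A_\tau\le2\delta^2+\norm\tau_\infty .
\end{equation}

\paragraph{Proof of the first point}
Let $\cC$ be compact and $\eta\in(0,1)$. A trajectory is \emph{$(\cC,\eta)$-lasting} if it has duration at most $\eta$, stays within distance $\eta$ of $\cC$, and satisfies $\P(A_\tau\ge1/\eta)\ge1-\eta$. This property becomes stronger when $\eta$ decreases. A nonempty compact set $\cC$ is a \emph{trap} if such trajectories exist for every $\eta$.

It is enough to show that $\cK$ is not a trap. Indeed, there is then $\eta_0$ such that $\P(A_\tau\ge1/\eta_0)\le1-\eta_0$ for all trajectories in $\cK$ of duration at most $\eta_0$. Restarting each time that $A$ reaches a multiple of $1/\eta_0$, we get $\P(A_\tau\ge k/\eta_0)\le(1-\eta_0)^k$, and so $\E A_\tau\le\eta_0^{-2}$.

Suppose that $\cK$ is a trap. The intersection of a chain of traps is a trap, because each of its neighborhoods contains a member of the chain. By Zorn's lemma, $\cK$ contains a minimal trap $\cC$. By \eqref{smallball}, $\cC$ is not a single point. We obtain a contradiction by checking the assumption of Lemma~\ref{lem slide}.

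Let $c\in\cC$ and $r\in(0,1)$. By minimality, $\cC'=\cC\setminus B(c,r/2)$ is not a trap. Choose $\delta=\delta(c,r)\in(0,r/2]$ such that no trajectory is $(\cC',\delta)$-lasting. Given a $(\cC,\eta)$-lasting trajectory with $\eta\le\delta/2$, set
$$\rho=\tau\wedge\inf\{t:\abs{Y_t-c}\le r\ \text{ or }\ A_t\ge1/\delta\}.$$
Then
\begin{equation}\label{hit}
A_\rho\le1/\delta,\qquad\P(\abs{Y_\rho-c}\le r)\ge\delta/2 .
\end{equation}
This is clear if $\abs{Y_0-c}\le r$. Otherwise $\abs{Y-c}\ge r$ on $[0,\rho]$, so the stopped trajectory stays within distance $\eta$ of $\cC'$. It is not $(\cC',\delta)$-lasting, hence $\P(A_\rho<1/\delta)>\delta$. On that event, either $\abs{Y_\rho-c}\le r$, or $\rho=\tau$ and $A_\tau<1/\eta$. The second case has probability at most $\eta\le\delta/2$, and \eqref{hit} follows.

Next we show that, for all $y\in\cC$ and $\eta'\in(0,1)$, some $(\cC,\eta')$-lasting trajectory starts in $\bar B(y,\eta')$. We use \eqref{hit} with $(c,r)=(y,\eta')$, taking $\eta$ so small that $1/\eta\ge1/\delta+1/\eta'$ and $\eta/\eta'<\delta/2$. Then $\P(A_\tau-A_\rho<1/\eta')\le\eta$. By Markov's inequality,
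$$\P\big(A_\tau-A_\rho<1/\eta'\,\big|\,\cF_\rho\big)\le\eta'$$
outside an event of probability less than $\delta/2$. So this inequality and $\abs{Y_\rho-y}\le\eta'$ hold together with positive probability. Restarting at $\rho$ gives the required trajectory.

Finally, fix $c\in\cC$ and $r\in(0,1)$, and apply \eqref{hit} to the trajectories just constructed, with $\eta'$ small. We obtain \eqref{reach} with $L=1/\delta(c,r)$ and $p=\delta(c,r)/2$. Lemma~\ref{lem slide} gives $\cC=\{c\}$, a contradiction.
\cqfd

\paragraph{Proof of the second point}
First fix $c\in\cK$. Call \emph{$\eta$-trajectory} a trajectory with values in $\cK$, duration at most $\eta$ and $\E\abs{Y_\tau-c}\le\eta$. Let $\cC_\eta$ be the closure of the set of their starting points, and let $\cC=\bigcap_{\eta>0}\cC_\eta$. These are nested compact subsets of $\cK$. They contain $c$, as we see by taking $\tau=0$.

Let $\delta>0$. There is $\eta_1\in(0,\eta_0]$ such that $\dist(\cdot,\cC)<\delta$ on $\cC_{\eta_1}$. For an $\eta$-trajectory with $\eta\le\eta_1$, set
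$$\rho=\tau\wedge\inf\{t:\dist(Y_t,\cC)\ge\delta\}.$$
On $\{\rho<\tau\}$ we have $Y_\rho\notin\cC_{\eta_1}$. So the trajectory restarted at $\rho$ is not an $\eta_1$-trajectory, which means that $\E[\abs{Y_\tau-c}\,|\cF_\rho]>\eta_1$. Consequently
\begin{equation}\label{exit}
\P(\rho<\tau)\le\eta/\eta_1 .
\end{equation}

Let $r>0$, $y\in\cC$ and $\eta\le\min(\delta,\eta_1/8,r/8)$. Take an $\eta$-trajectory with $\abs{Y_0-y}\le\delta$. Stop it at $\rho$, or when $A$ reaches $4C_0$ if this happens earlier. By \eqref{exit}, the first point and Markov's inequality, the stopped trajectory ends in $\bar B(c,r)$ with probability at least $1-\frac18-\frac14-\frac18=\frac12$. Since $\delta$ is arbitrary, Lemma~\ref{lem slide} applies with $L=4C_0$ and $p=1/2$. Hence $\cC=\{c\}$.

Now take $\delta\le1/(8K)$. We use \eqref{smallball} before $\rho$ and the first point after $\rho$. For every $\eta$-trajectory with $\eta\le\eta_1$, this gives
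$$\E A_\tau\le2\delta^2+\eta+C_0\eta/\eta_1 .$$
Choosing $\delta$ small and then $\eta=\eta(c)$ small makes the right side at most $\eps$.

To make the choice independent of $c$, cover $\cK$ by finitely many balls $B(c_i,\eta(c_i)/2)$ with $c_i\in\cK$, and set $\eta=\min_i\eta(c_i)/4$. If $\E\abs{Y_\tau-c}\le\eta$, then $\dist(c,\cK)\le\eta$. So $\E\abs{Y_\tau-c_i}\le\eta(c_i)$ for some $i$.
\cqfd

\section{Applications}

\subsection{Two ways to check (B.2)}

Vectors $a_1,\dots,a_k$ \emph{positively span} $\R^N$ if $\max_ja_j\cdot y>0$ for all $y\ne0$. The first condition below is a form of the condition (wAB) of \cite{XZ}, where it is used together with the Bensoussan--Frehse condition. The second is a viability condition, in the spirit of \cite{BQR}.

\begin{prop}\label{prop check}
Let (B.1) hold.
\begin{enumerate}
\item Suppose that $a_1,\dots,a_k$ positively span $\R^N$ and that, for all $j$, $\theta$ and $z$,
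\begin{equation}\label{wab}
a_j\cdot f(\theta,z)\le C\big(1+|a_j^\top z|(1+\abs z)\big).
\end{equation}
Then (B.2) holds for every ball $\cO$.
\item Let $\cO$ be a bounded open set of class $C^3$, and let $\psi$ be the signed distance to $\partial\cO$, positive outside. Suppose that, for all $\theta$,
\begin{equation}\label{inv}
\nabla\psi(w)\cdot f(\theta,z)\le\frac12\tr\big(z^\top\nabla^2\psi(w)z\big)\qquad\text{whenever }w\in\partial\cO,\ \ \nabla\psi(w)^\top z=0 .
\end{equation}
Then (B.2) holds for $\cO$.
\end{enumerate}
\end{prop}

\paragraph{Proof of the proposition}
Consider a tame trajectory of duration at most $T'$ that ends in $\cO$.

Under \eqref{wab} we have $a_j\cdot f(\theta_s,Z_s)\le C+a_j^\top Z_sV_s$ for a progressively measurable $V$ with $\abs V\le C(1+\abs Z)$. Since $\int_0^\tau\abs V^2ds$ is bounded, Girsanov's theorem gives $a_j\cdot Y_0\le\sup_{y\in\cO}a_j\cdot y+CT'$ for each $j$. These inequalities bound $Y_0$.

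Under \eqref{inv}, write $\mathcal L\varphi(y)=\frac12\tr(z^\top\nabla^2\varphi(y)z)-\nabla\varphi(y)\cdot f(\theta,z)$. Let $y\notin\cO$ be close to $\partial\cO$, let $w$ be its projection on $\partial\cO$, and let $\nu=\nabla\psi(y)=\nabla\psi(w)$. We use \eqref{inv} at $(w,z-\nu\nu^\top z)$ and (B.1) to get
$$\mathcal L\psi(y)\ge-C\abs z^2\psi(y)-C(1+\abs z)|\nu^\top z| .$$
By Young's inequality,
$$\mathcal L(\psi^3)=3\psi^2\mathcal L\psi+3\psi|\nu^\top z|^2\ge-C(1+\abs z^2)\psi^3$$
at such points. Choose a $C^2$ function $\varphi$ that equals $(\psi^+)^3$ near $\bar\cO$, is positive outside $\bar\cO$, and is constant near infinity. Then $\mathcal L\varphi\ge-C(1+\abs z^2)\varphi$ on all of $\R^N$. By tameness, $e^{C(t+A_t)}\varphi(Y_t)$ is a bounded nonnegative submartingale. It vanishes at $\tau$, so $Y_0\in\bar\cO$.
\cqfd

Here are two examples of \eqref{wab}. In both, Theorem~\ref{thm main} applies on any horizon, for bounded uniformly continuous path-dependent terminal conditions of any size. We write $(e_i)$ for the canonical basis of $\R^N$.

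\paragraph{Incomplete market equilibria.}
Kardaras, Xing and \v Zitkovi\'c \cite{KXZ} characterize Radner equilibria with exponential utilities by the system with $z^i=(\mu^i,\nu^i)$ and
$$f^i(z)=-\tfrac12|\nu^i|^2+\tfrac12\lambda^2-\lambda\mu^i,\qquad\lambda=\sum_j\alpha_j\mu^j,\qquad\alpha_j>0,\quad\sum_j\alpha_j=1 .$$
They solve it close to Pareto optimality, and \cite{XZ} solves it in the nondegenerate Markovian case. Since $-f^i\le\frac12|z^i|^2$ and $\sum_i\alpha_if^i\le0$, condition \eqref{wab} holds with the vectors $-e_1,\dots,-e_N,\alpha$.

\paragraph{Nonzero-sum games.}
Let $N$ players choose bounded controls $\alpha=(\alpha^1,\dots,\alpha^N)$ in Euclidean spaces. Under $\P^\alpha$ the process $W$ has drift $\mu(\alpha)$, where $\mu$ is continuous with linear growth. Player $i$ minimizes $\E^\alpha[\xi^i+\int_0^T\ell^i(\alpha_s)ds]$, with $\ell^i$ continuous. Suppose that the static game with costs $\ell^i(\alpha)+z^i\mu(\alpha)$ has a Borel Nash point $\hat\alpha(z)$ of linear growth, whose costs $f^i(z)$ satisfy (B.1). Suppose also that
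$$\ell^i(\alpha)\le C\ \text{ when }\alpha^i=0,\qquad\sum_i\ell^i\ge-C .$$
Comparing $\hat\alpha^i$ with $0$ gives \eqref{wab} for $e_i$, and summing the costs gives it for $-\sum_ie_i$. For bounded $\xi$ satisfying (F.2), the control $\hat\alpha(Z)$ is therefore bounded. It is a Nash equilibrium: by Girsanov's theorem, player $i$ pays $Y_0^i$, and pays at least $Y_0^i$ after any unilateral deviation.

\subsection{Unbounded terminal conditions}

Under the condition (AB) of \cite{XZ}, the bound on $Z$ does not require $\xi$ to be bounded. This gives a version for quadratic systems of \cite[Proposition 2.3]{Ric}.

\begin{thm}\label{thm unbounded}
Let (B.1) and (F.2) hold, with $\xi\in L^2$. Suppose that $a_1,\dots,a_k$ positively span $\R^N$ and that $a_j\cdot f(\theta,z)\le C(1+|a_j^\top z|^2)$. Then \eqref{bsde} has a solution with $Z$ bounded. It is unique among the solutions such that $Y_t-\E_t\xi$ is bounded.
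\end{thm}

\paragraph{Proof of the theorem}
Write $\E_t\xi=\E\xi+\int_0^tH_sdW_s$. By \eqref{jensen} and \eqref{density} below, $\abs H^2\le\Lambda$. For any solution, the pair $\tilde Y_t=Y_t-\E_t\xi$, $\tilde Z=Z-H$ has terminal value $0$ and generator
$$\tilde f\big((\theta,H),z\big)=f(\theta,z+H),$$
where $H$ is viewed as one more parameter, ranging in a fixed ball. This generator satisfies \eqref{wab} and the first two points of (B.1), which are all that Propositions~\ref{prop energy} and~\ref{prop check}.1 use.

Fix $R$ and consider solutions with $|\tilde Y|\le R$. Both conclusions of Proposition~\ref{prop energy} hold for $(\tilde Y,\tilde Z)$ restarted at any time. They pass to $(Y,Z)$, with other constants, because on an interval of length $\eta$ we have $\int\abs H^2ds\le\Lambda\eta$ and $\E_t\abs{\int H\,dW}\le\sqrt{\Lambda\eta}$. So the proof of Lemma~\ref{lem slice} applies to the family of solutions with $|\tilde Y|\le R$, and Lemma~\ref{lem stab} gives uniqueness.

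If $Z$ is bounded on $[t_0,T]$, then $\tilde Y_t=\E_t\int_t^Tf\,ds$ is bounded, so $(\tilde Y,\tilde Z)$ is tame. Proposition~\ref{prop check}.1 gives $|\tilde Y|\le R$ with $R$ independent of $t_0$. Existence then follows from \eqref{propag} and Lemma~\ref{lem local}, as for point 2 of Theorem~\ref{thm main}.
\cqfd

\subsection{Parabolic systems and time approximation}

Let $b$ and $\sigma$ be as in Remark~\ref{rem data}; no ellipticity is assumed. Consider the system
\begin{equation}\label{pde}
\partial_tu^i+\tfrac12\tr(\sigma\sigma^\top\nabla^2u^i)+b\cdot\nabla u^i+f^i(t,x,u,\nabla u\,\sigma)=0,\qquad u(T,\cdot)=g .
\end{equation}
Let $X^{t,x}$ follow the dynamics \eqref{sde} after time $t$, with $X^{t,x}_s=x$ for $s\le t$. When it exists, let $(Y^{t,x},Z^{t,x})$ be the admissible solution with data $(g(X^{t,x}_T),X^{t,x})$.

\begin{prop}
Let (B.1) and (B.2) hold, and let $g$ be Lipschitz with values in a compact subset of $\cO$. Then $u(t,x):=Y_t^{t,x}$ is deterministic and Lipschitz in $x$, uniformly in $t\in[0,T]$. A classical solution of \eqref{pde} on $[t_0,T]\times\R^m$ that is bounded and has a bounded gradient coincides with $u$. In particular, its gradient has a bound that does not depend on $t_0$.
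\end{prop}

\paragraph{Proof of the proposition}
The constant in (F.2) and the set \eqref{compact} do not depend on $(t,x)$. So $|Z^{t,x}|\le R$ for a fixed $R$. Let $\pi_R$ be the projection on $\bar B(0,R)$. Then $(Y^{t,x},Z^{t,x})$ solves the Markovian BSDE with the Lipschitz generator $f(\cdot,\pi_R(\cdot))$, and the first assertion is classical. The second follows from It\^o's formula and from uniqueness for Lipschitz BSDEs, after enlarging $R$.
\cqfd

\begin{rem}
The same truncation settles the time discretization. Suppose that the coefficients of the truncated equation are $\frac12$-H\"older in time. For every sufficiently large fixed $R$ the truncation creates no error. So the backward Euler scheme with step $h$ and generator $f(\cdot,\pi_R(\cdot))$ approximates $(Y,Z)$ with the mean square error $O(h)$ of the Lipschitz theory \cite[Chapter 5]{Zhang}.
\end{rem}

\section{Some counterexamples}

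In this section $d=1$, $T=1$ and $X=W$.

\subsection{A discontinuous terminal condition}

Non-uniqueness for measurable data appears in \cite{Wang}. The next example shows directly that (F.1) cannot be removed from Theorem~\ref{thm main}.

\begin{prop}
There is a generator $f(z)$ on $\R^3$, satisfying (B.1) and \eqref{wab}, such that the terminal condition $\xi=2\pi\mathbf 1_{\{W_1>0\}}e_3$ has infinitely many bounded solutions.
\end{prop}

\paragraph{Proof of the proposition}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $f(z)=0$ if $z^3=0$, and otherwise
$$f(z)=\frac{z^3}2\,\chi\Big(\frac{|(z^1,z^2)|}{|z^3|}\Big)\,(z^2,-z^1,0).$$
This function is homogeneous of degree two and smooth away from $0$, so (B.1) holds. On its support, $\abs{a\cdot z}\ge|z^3|/3$ for $a=\pm e_3$, $\pm(e_3+e_1/3)$ and $\pm(e_3+e_2/3)$. This gives \eqref{wab}.

Let $m_t=2\pi\P(W_1>0|\cF_t)$. By It\^o's formula, for every $\eps\in[-1,1]$ the process
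$$Y_t=\big(\eps(\cos m_t-1),\ \eps\sin m_t,\ m_t\big)$$
is a solution. It ends at $\xi$ and starts from $(-2\eps,0,\pi)$.
\cqfd

\subsection{Superquadratic generators}

For scalar equations, Lipschitz data give a bounded $Z$ for every growth in $z$ \cite[Proposition 2.3]{Ric}. For systems, quadratic growth is the limit, even under the natural analogue of \eqref{wab}.

\begin{prop}
Let $l>1$ and $N=2$. There are a smooth compactly supported $g$ and a generator $f(t,x,z)=q(z)+k(t,x)$, with $k$ bounded and Lipschitz, such that
$$\abs{q(z)-q(z')}\le C(\abs z^l+\abs{z'}^l)\abs{z-z'},\qquad\abs{q(z)}\le C\abs{a\cdot z}\abs z^l\quad\text{for }a=(\pm3,\pm1),$$
and such that the system with $\xi=g(W_1)$ has no solution with $Z$ bounded.
\end{prop}

\paragraph{Proof of the proposition}
Set $\alpha=1-1/l$, $\varrho=(x^2+t)^{1/2}$, $w=x/\varrho\in[-1,1]$ and $v=(x\varrho^{\alpha-1},\varrho^\alpha)$. Then
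$$\partial_xv=\varrho^{\alpha-1}\big(1-(1-\alpha)w^2,\ \alpha w\big),\qquad-\Big(\partial_t+\frac12\partial_x^2\Big)v=\varrho^{\alpha-2}P(w),$$
where $P$ is a polynomial with values in $\R^2$. The map $J(w)=\alpha w/(1-(1-\alpha)w^2)$ is a diffeomorphism of $[-1,1]$. So there is a smooth $Q$, supported in $(-2,2)$, such that
$$Q(J(w))=\big(1-(1-\alpha)w^2\big)^{-l-1}P(w),\qquad\abs w\le1 .$$
Put $q(z)=(z^1)^{l+1}Q(z^2/z^1)$ if $z^1>0$, and $q(z)=0$ otherwise. This function is positively homogeneous of degree $l+1$, smooth away from $0$, and supported in $\{|z^2|\le2z^1\}$. The stated bounds follow. Since $(\alpha-1)(l+1)=\alpha-2$, we have $\partial_tv+\frac12\partial_x^2v+q(\partial_xv)=0$ away from $(0,0)$.

Let $u=\chi(x)v$, where $\chi$ is smooth, compactly supported and equal to $1$ near $0$. The function $k=-\partial_tu-\frac12\partial_x^2u-q(\partial_xu)$ vanishes for small and for large $\abs x$, so it is bounded and Lipschitz on $[0,1]\times\R$. Take $g=u(1,\cdot)$. By uniqueness for Lipschitz BSDEs, a solution with $Z$ bounded would satisfy $Z_t=\partial_xu(t,W_t)$ on every interval $[t_0,1]$ with $t_0>0$. This is impossible, because $\partial_xu$ is continuous for $t>0$ and $\abs{\partial_xu(t,0)}=t^{-1/(2l)}$.
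\cqfd

\begin{rem}
Assumption (B.2) cannot be removed either. Identify $\R^2$ with $\mathbb C$, and let $f(z)$ be half the complex square of $z$. Take $\xi=2\pi iF(W_1)$, where $F$ is the standard Gaussian distribution function. For a bounded solution, $e^Y$ would be a martingale, and then $e^{Y_0}=\E e^\xi=0$.

Finally, the bound in (B.2) has to be uniform in the argument $y$ of the generator. If $f(y,z)=\frac12y\abs z^2$ is cut off so as to vanish for $\abs y\ge2$, every bounded solution satisfies $\abs Y\le\max(2,\norm\xi_\infty)$. However, for data in the unit sphere, \eqref{pde} is then the harmonic map heat flow, which can blow up in space dimension three \cite{CG}.
\end{rem}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem stab}}

Write $\delta Y=Y-\bar Y$, and similarly $\delta Z$, $\delta X$ and $\delta f$. Set $\beta=1+\abs Z+|\bar Z|$. Let $[a,b]$ be short for $Z$ and $\bar Z$. Then $\E_\rho\int_\rho^b\beta^2ds\le6\eps_0$ for deterministic $\rho\in[a,b]$. Martingales are continuous, so the same holds for stopping times. For a continuous adapted process $H\ge0$, we apply this at the first time when $H$ exceeds $\lambda$ and we integrate in $\lambda$. This gives
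\begin{equation}\label{carleson}
\E_a\int_a^b\beta_s^2H_sds\le6\eps_0\,\E_a\sup_{[a,b]}H .
\end{equation}
By It\^o's formula and the Burkholder--Davis--Gundy inequality,
$$\mathcal N:=\E_a\Big[\sup_{[a,b]}\abs{\delta Y}^2+\int_a^b\abs{\delta Z}^2ds\Big]\le C\,\E_a\Big[\abs{\delta Y_b}^2+\int_a^b\abs{\delta Y}\abs{\delta f}ds\Big]$$
with a universal constant. By (B.1), $\abs{\delta f}\le K\beta\abs{\delta Z}+K\beta^2(\abs{\delta X}+\abs{\delta Y})$. Young's inequality and \eqref{carleson} then yield
$$\mathcal N\le C\,\E_a\abs{\delta Y_b}^2+\frac12\mathcal N+CK^2\eps_0\Big(\mathcal N+\E_a\sup_{[a,b]}\abs{\delta X}^2\Big).$$
We choose $\eps_0$ such that $CK^2\eps_0\le1/4$. Since $\mathcal N$ is finite, we obtain $\mathcal N\le C\,\E_a[\abs{\delta Y_b}^2+\sup\abs{\delta X}^2]$. It remains to iterate over the $k$ intervals. \cqfd

\subsection{Proof of Lemma~\ref{lem local}}

We first note that, for a square integrable progressively measurable process $H$ and a deterministic remainder $o(t-s)$,
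\begin{equation}\label{density}
\E_s\int_s^t\abs{H_u}^2du\le\Lambda(t-s)+o(t-s)\ \text{ for all }s<t\qquad\Longrightarrow\qquad\abs H^2\le\Lambda\ \text{ a.e.}
\end{equation}
Indeed, consider the process equal to $(t-s)^{-1}\E_s\int_s^t\abs{H_u}^2du$ on each interval $(s,t]$ of a dyadic partition. By martingale convergence on the product of time and probability, it converges to $\abs H^2$ in $L^1(dt\otimes d\P)$ as the mesh tends to $0$.

Let $R^2=4\Lambda'$. The generator $f(\cdot,\pi_R(\cdot))$ is bounded and Lipschitz in $(x,y,z)$. Let $(Y,Z)$ solve the corresponding BSDE with value $\zeta$ at $t_0$. Then $Y_t-\E_t\zeta$ is bounded. For $(t_0-h)^+\le s\le t\le t_0$, we compare $(Y,Z)$ and $(Y^{s,t},Z^{s,t})$ on $[t,t_0]$ by the usual estimate for Lipschitz BSDEs:
$$\E_s\abs{Y_t-Y_t^{s,t}}^2\le e^{C_Rh}\,\E_s\Big[\abs{\zeta-\zeta^{s,t}}^2+\int_t^{t_0}\abs{X_u-X_u^{s,t}}^2du\Big].$$
Here $C_R$ depends only on $K$ and $R$. If $h\le1$ and $e^{C_Rh}\le2$, the right side is at most $4\Lambda'(t-s)$. Since the generator is bounded,
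$$\Big|\int_s^tZ_udW_u-(Y_t-\E_sY_t)\Big|\le C(t-s).$$
By \eqref{jensen} and \eqref{density} we get $\abs Z\le R$ on $[(t_0-h)^+,t_0]$. So the truncation is not active there, and $(Y,Z)$ solves the original system. \cqfd

\end{document}
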